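\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\Frob}{Frob}
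\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Quadratic Twists of Symplectic $L$-functions and the Even Case of Goldfeld's Conjecture in Higher Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider quadratic twists of regular algebraic cuspidal representations of $\GL_{2n}$ over $\Q$ of symplectic type. Assuming ordinarity at $2$, a condition at one ramified prime, and conditions on the Galois representation modulo $4$, we prove that the central $L$-value is non-zero for $100\%$ of the twists with root number $+1$. The proof turns a central zero into a Selmer class by means of congruences between Hermitian modular forms, and then applies Smith's theorem on $2^\infty$-Selmer groups.

In particular, the even case of Goldfeld's conjecture holds for the symmetric cube $L$-function of every elliptic curve over $\Q$ with good ordinary reduction at $2$, non-integral $j$-invariant and surjective mod $4$ representation. It also holds for cuspidal $L$-functions of arbitrarily large degree.
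\end{abstract}

\maketitle
\tableofcontents

\section{Notation and Conventions}\label{notation}

We write $G_F$ for the absolute Galois group of a field $F$, and $I_v$ for an inertia group at a place $v$. We fix an isomorphism $\C\cong\overline{\Q}_2$, so that a complex number has two absolute values, $|\cdot|_\infty$ and $|\cdot|_2$. The symbol $|\cdot|$ denotes the normalized absolute value of a local field or of a ring of ad\`eles. Parabolic induction and Jacquet modules are normalized.

Let $\eps$ be the $2$-adic cyclotomic character, to which we give Hodge--Tate weight $+1$. Uniformizers correspond to geometric Frobenius elements $\Frob_v$. Thus a de Rham character $\eta$ of $G_{\Q_2}$ of weight $s$ and its Weil--Deligne representation are related by
\begin{equation}\label{character}
\eta(x)=x^s\,\WD(\eta)(x)\qquad(x\in\Q_2^\times).
\end{equation}
We view $L$-parameters at finite places as Weil--Deligne representations $\phi$, and write $\phi^{ss}$ for the underlying semisimple representation of the Weil group.

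For a nilpotent or unipotent operator with Jordan blocks of sizes $j_1,j_2,\dots$, put
$$\mu=\sum_i (j_i^3-j_i)/12 .$$
By convexity, $\mu$ does not increase under specialization, or on passing to the graded space of a stable filtration. It vanishes only when all blocks have size $1$. We write $\mu(\phi)$ for its value on the monodromy operator of $\phi$.

The letter $d$ denotes a squarefree integer of either sign, and $\chi_d$ is the character of $\Q(\sqrt d)$. Densities are natural densities for the ordering by $|d|_\infty$. ``Almost all $d$'' means all $d$ outside a set of density zero.

\section{Introduction}

Goldfeld \cite{Go} conjectured that almost every quadratic twist of an elliptic curve over $\Q$ has the smallest analytic rank that its root number allows. The \emph{even case} is the assertion that almost all twists with root number $+1$ have non-zero central value. Smith \cite{Sm1,Sm2,Sm3} proved the analogue of the conjecture for $2^\infty$-Selmer coranks. Burungale and Tian \cite{BT1} combined his work with a $2$-converse theorem to obtain the even case for the congruent number curve, and a proof of the conjecture for all elliptic curves over $\Q$ has recently been announced by OpenAI \cite{OA1}; see also \cite{BT2}.

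The same behavior is expected of symplectic $L$-functions of any degree, but much less is known once the degree is at least four. Radziwi\l\l\ and Yang \cite{RY} showed that a cuspidal $L$-function of degree four has infinitely many non-vanishing twists by Dirichlet characters. Dimitrov, Januszewski and Raghuram \cite{DJR} treated twists of $p$-power conductor for ordinary symplectic representations of $\GL_{2n}$ of sufficiently regular weight. Neither result produces quadratic characters. We know of no cuspidal representation of $\GL_m(\A_\Q)$ with $m\geq4$ for which even a positive proportion of the quadratic twists had been shown not to vanish. In this paper we prove the even case of Goldfeld's conjecture for a class of such representations.

\subsection{Symplectic $L$-functions}
Let $\Pi$ be a self-dual cuspidal representation of $\GL_{2n}(\A_\Q)$ whose archimedean parameter restricts on $\C^\times$ to $\bigoplus_i (z/\bar z)^{\pm a_i}$, where
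$$a_1>\dots>a_n>0,\qquad a_i\in\tfrac12+\Z .$$
Then $\Pi$ is tempered at every place. There is a $2$-adic representation of $G_\Q$, de Rham with weights $\frac12\pm a_i$, whose Frobenius semisimple Weil--Deligne representation at each prime $v$ is the parameter of $\Pi_v\otimes|\cdot|^{1/2}$ (see \cite[Theorem 2.1.1]{BLGGT} and \cite{Ca1,Ca2}).

\begin{definition}
A \emph{symplectic pair} $(\Pi,T)$ consists of such a $\Pi$ and a model $T\cong\Z_2^{2n}$ of its Galois representation with a perfect equivariant alternating pairing $\langle\ ,\ \rangle:T\times T\to\Z_2(1)$. We put $V=T\otimes\Q_2$ and $\Tb=T/2T$, and let $\overline G$ be the image of $G_\Q$ in $\GL(\Tb)$. The pair is \emph{ordinary} if $V$ has a $G_{\Q_2}$-stable subspace $V^+$ whose Hodge--Tate weights are the $n$ positive weights of $V$. A \emph{refinement} is a $\overline G$-invariant quadratic form $Q:\Tb\to\F_2$ whose polar form is $\langle\ ,\ \rangle$ mod $2$.
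\end{definition}

The quadratic forms with this polar form are a torsor under $\Tb$, so a refinement exists whenever $H^1(\overline G,\Tb)=0$. Let $w(d)=\pm1$ be the root number of $\Pi\otimes\chi_d$, and let
$$h(d)=\dim H^1_f(\Q,V\otimes\chi_d)$$
be the dimension of the Bloch--Kato Selmer group \cite{BK}.

\subsection{Main Results}

\begin{assumptions}\label{assumptions}
Let $(\Pi,T)$ be a symplectic pair with the following properties.
\begin{enumerate}
\item $\Pi_2$ is unramified and the pair is ordinary.
\item $V$ is absolutely irreducible and $H^1(\overline G,\Tb)=0$.
\item Only scalars in $\operatorname{End}(\Tb)$ commute both with $\overline G$ and with the operators $(g-1)/2$, where $g\in G_\Q$ acts trivially on $\Tb$. Moreover, for every $G_\Q$-stable lattice $T\subsetneq T'\subsetneq\frac12T$,
$$\int_{G_\Q}\bigl(\dim (T'/2T')^g-\dim\Tb^g\bigr)\,dg<0 .$$
\item There is an odd prime $q$ at which one of the following holds.
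\begin{enumerate}
\item $\Pi_q$ is the twist of the Steinberg representation by a character $\nu$ with $\nu^2=1$, and some refinement vanishes on the image of the saturated $G_{\Q_q}$-stable submodule of $T$ of rank $n$.
\item The conductor exponent of $\Pi_q$ is odd, $\dim\Tb^{I_q}=\dim V^{I_q}$, and $\dim\Tb^g$ is odd for some $g\in I_q$.
\end{enumerate}
\end{enumerate}
Let $\cD$ be the set of all squarefree integers in case (a), and of those prime to $q$ in case (b).
\end{assumptions}

Condition (3) is automatic when $\Tb$ is absolutely irreducible.

\begin{theorem}[Main Theorem]\label{main}
Under Assumptions \ref{assumptions}, each value of $w(d)$ is taken on a subset of $\cD$ of positive density. For almost all $d\in\cD$ we have
$$L(\tfrac12,\Pi\otimes\chi_d)\neq0\iff w(d)=+1,\qquad\text{and}\qquad h(d)=\frac{1-w(d)}2 .$$
\end{theorem}

\begin{corollary}\label{cube}
Let $E/\Q$ be an elliptic curve with good ordinary reduction at $2$ and $j(E)\notin\Z$, such that $G_\Q\to\operatorname{Aut}(E[4])$ is surjective. Then
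$$L(\Sym^3E\otimes\chi_d,2)\neq0$$
for $100\%$ of the squarefree integers $d$ for which this $L$-function has root number $+1$. These $d$ have positive density.
\end{corollary}

\begin{corollary}\label{half}
Let $(\Pi,T)$ be an ordinary symplectic pair of odd conductor, with $\Tb$ absolutely irreducible and $H^1(\overline G,\Tb)=0$. Suppose $\Tb$ is ramified at a prime $q$ which divides the conductor exactly once. Then $L(\frac12,\Pi\otimes\chi_d)\ne0$ for exactly $50\%$ of the squarefree $d$ prime to $q$.
\end{corollary}

\begin{corollary}\label{large}
For every prime $\ell\equiv7\bmod 8$ there are infinitely many cuspidal representations $\Pi$ of $\GL_{\ell-1}(\A_\Q)$, with distinct archimedean components, such that $L(\frac12,\Pi\otimes\chi_d)\neq0$ for exactly $50\%$ of the squarefree $d$ prime to $\ell$.
\end{corollary}

The representations in Corollary \ref{large} are induced from Hecke characters of $\Q(\mu_\ell)$. We pass from Selmer groups to $L$-values by the following rank zero converse theorem, which makes no hypothesis on $\Tb$.

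\begin{theorem}\label{converse}
Let $(\Pi,T)$ be an ordinary symplectic pair such that $\Pi_2$ is unramified up to a quadratic twist. Let $K$ be an imaginary quadratic field in which $2$ splits, such that $V|_{G_K}$ is absolutely irreducible and the base change $\Pi_K$ has root number $+1$. Then
$$L(\tfrac12,\Pi_K)=0\quad\Longrightarrow\quad H^1_f(K,V)\neq0 .$$
\end{theorem}

\begin{remark}
The closest predecessor of Theorem \ref{converse} is the theorem of Skinner and Urban \cite{SU}. They deform a holomorphic Eisenstein series on a unitary group, and they require a gap in the Hodge--Tate weights at the center, which excludes $\Sym^3E$. We start from a non-tempered \emph{cusp} form whose weight lies below the discrete series range. Its ordinary congruences can be produced directly on Fourier expansions, also at the prime $2$, by the method of Taylor's thesis \cite{Ta}. The construction of Selmer classes from congruences goes back to Ribet \cite{Ri}. Deformations of non-tempered forms are used for this purpose by Bella\"iche and Chenevier \cite{BC}, and congruences between theta series and cusp forms on a unitary group are used for elliptic curves in \cite{OA2}. All arguments of this kind must bound the monodromy at bad primes; see \cite{SU,BC} and the recent work of Mundy \cite{Mu}. We do this in Lemma \ref{projector}.
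\end{remark}

\begin{remark}
We use Mok's classification \cite{Mok} for quasi-split unitary groups as a black box. The results on which it was originally conditional are the subject of \cite{AGIKMS} and, for the weighted fundamental lemma, of the recent preprints \cite{HD,GP}.

When $w(d)=-1$ we determine $h(d)$ for almost all $d$, but we do not prove that the central zero is simple. Note also that Assumption (2) excludes $\overline G=\operatorname{Sp}_{2n}(\F_2)$ for $n\geq2$.
\end{remark}

Section \ref{prelim} collects what we need about Hermitian modular forms, their Galois representations, and Smith's theorem. In Section \ref{proof} we prove Theorem \ref{converse}, compare the parity of $2$-Selmer ranks with root numbers, and deduce the Main Theorem. The corollaries are proved in Section \ref{applications}.

\section{Preliminaries}\label{prelim}

\subsection{Hermitian modular forms}\label{hermitian}
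Let $K\subset\C$ be an imaginary quadratic field in which $2=\mathfrak p\bar{\mathfrak p}$ splits, with $\mathfrak p$ determined by $\C\cong\overline\Q_2$. Put $N=n+1$, and let $G=U(N,N)$ be the unitary group of the matrix $\left(\begin{smallmatrix}0&1_N\\-1_N&0\end{smallmatrix}\right)$ over $\cO_K$. We identify $G(\Q_2)$ with $\GL_{2N}(\Q_2)$ through $\mathfrak p$. Write
$$\mathbf m(a)=\begin{pmatrix}a&0\\0&(a^*)^{-1}\end{pmatrix},\qquad \mathbf n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}\quad(b=b^*).$$
The group $G(\mathbb R)$ acts on $\mathcal H=\{z\in M_N(\C):(z-z^*)/i>0\}$. If $\gamma$ has lower blocks $C,D$, its automorphy factor is $J(\gamma,z)=(Cz+D,\ \overline C\,{}^tz+\overline D)$.

For integers $\kappa=(\kappa_1\geq\dots\geq\kappa_N)$, let $(\rho_\kappa,W)$ be the external tensor square of the representation of $\GL_N$ of highest weight $\kappa$. Adding an integer $t$ to all the $\kappa_i$ gives a weight $\kappa+t$ with the same space $W$. A modular form of weight $\kappa$ and level $\cK\subset G(\widehat\Z)$ is a function $F:\mathcal H\times G(\A_f)/\cK\to W$, holomorphic in $z$, with $F(\gamma z,\gamma g)=\rho_\kappa(J(\gamma,z))F(z,g)$ for $\gamma\in G(\Q)$. The space $S_\kappa(\cK)$ of cusp forms is the sum of the spaces $\tau_f^{\cK}$, where $\tau$ runs over the cuspidal representations for which $\tau_\infty$ is the lowest weight module of weight $\kappa$. This module has infinitesimal character $\{\pm(\kappa_i-i+\frac12)\}$, and lies in the discrete series if $\kappa_N\geq N$. Put
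$$\Sigma\kappa=\sum_i\kappa_i,\qquad A(\kappa)=\sum_i(\kappa_i-i+\tfrac12)=\Sigma\kappa-N^2/2 .$$

There is a Fourier expansion $F(z,g)=\sum_{\beta\geq0}c_F(\beta,g)e^{2\pi i\tr\beta z}$ over Hermitian matrices $\beta\in M_N(K)$. Left translation of $g$ by $\mathbf n(b)$ multiplies $c_F(\beta,g)$ by the value at $\tr\beta b$ of the standard additive character of $\A_f$, and
\begin{equation}\label{levi}
c_F(\beta,\mathbf m(a)g)=\rho_\kappa\bigl((a^*)^{-1},{}^ta^{-1}\bigr)\,c_F(a^*\beta a,g)\qquad(a\in\GL_N(K)).
\end{equation}
Let $\A_f^{(2)}$ be the finite ad\`eles away from $2$, and let $\mathcal G=G(\A_f^{(2)})\times\mathbf m(\GL_N(\cO_K\otimes\Z_2))$. Fix a $2$-adic norm on $W$ and put
$$\|F\|=\sup_{\beta,\ g\in\mathcal G}|c_F(\beta,g)|_2 .$$
This is finite. Indeed, by \eqref{levi}, the Iwasawa decomposition and the finiteness of class numbers, it suffices to consider finitely many $g$. For each of them, $F(\cdot,g)$ is a linear combination of forms with algebraic Fourier coefficients of bounded denominator \cite{Sh,Lan}. It is a norm because $G(\Q)$ is dense in $G(\Q_2)$. We use the same formula for differences of Fourier expansions of different weights $\kappa+t$. The group $G(\A_f^{(2)})$ acts on Fourier expansions by isometries which do not depend on the weight.

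From now on $\cK=\prod\cK_v$ is neat, and $\cK_2$ consists of the matrices congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo some $2^r$. Let $u\in G(\Q_2)$ be the component at $2$ of $\mathbf m(2)\in G(\Q)$, and define
$$UF(z,g)=2^{2\Sigma\kappa-2N^2}\sum_{b\in M_N(\Z_2)/4}F(z,g\,\mathbf n(b)u).$$
By \eqref{levi}, for $g\in\mathcal G$ we have $c_{UF}(\beta,g)=c_F(4\beta,\mathbf m(2)^{-1}gu)$ if $\beta$ is $2$-integral, and $c_{UF}(\beta,g)=0$ otherwise. Since $\mathbf m(2)^{-1}gu\in\mathcal G$, the operator $U$ has norm at most $1$, and its action on Fourier expansions does not depend on the weight. On $S_\kappa(\cK)$, the limit $e=\lim_jU^{j!}$ is the projector onto the generalized eigenspaces with $2$-adic unit eigenvalues.

By the theory of the canonical lifting from Jacquet modules, the non-zero eigenvalues of $U$ on $\tau_2^{\cK_2}$ are the numbers
\begin{equation}\label{eigenvalue}
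2^{2A(\kappa)}\,\frac{\det\phi'(2)}{\det\phi''(2)} .
\end{equation}
Here $(\phi',\phi'')$ runs over the parameters of those constituents of the Jacquet module of $\tau_2$ to $\GL_N\times\GL_N$ which have a non-zero vector of principal level $2^r$. In particular $\det\phi'$ and $\det\phi''$ are trivial on $1+2^r\Z_2$.

The next lemma is Hida's boundedness argument; compare \cite{Ta}.

\begin{lemma}\label{bounded}
For fixed $\kappa$ and $\cK$, the dimension of $eS_{\kappa+t}(\cK)$ is bounded as $t\to\infty$.
\end{lemma}
\begin{proof}
Put $\lambda=\kappa+t-N$, and let $\xi$ be the representation of $\GL_{2N}$ of highest weight $(\lambda_1,\dots,\lambda_N,-\lambda_N,\dots,-\lambda_1)$. For large $t$, the space $S_{\kappa+t}(\cK)$ embeds Hecke equivariantly in the middle Betti cohomology of $G(\Q)\backslash\mathcal H\times G(\A_f)/\cK$ with coefficients in $\xi$ \cite{BW}. The normalizing factor of $U$ is $2^{2\Sigma\lambda}$.

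On the Weyl module of $\xi$ over $\Z_2$, the operator $2^{2\Sigma\lambda}\xi(u)$ is integral. Its reduction mod $2$ is the projector onto an extreme eigenspace of $u$. This eigenspace is an irreducible representation of $\GL_N\times\GL_N$ of dimension $\dim W$.

The manifold has finite homotopy type, so its cohomology is computed by a finite complex of powers of $\xi$ with exponents independent of $t$. On this complex $U$ is represented by matrices whose entries are fixed integral combinations of operators $2^{2\Sigma\lambda}\xi(x)$ with $x\in\cK_2u\cK_2$. These matrices have bounded rank mod $2$, and hence a bounded number of unit eigenvalues.
\end{proof}

For even $m$, we use the Weil representation $\omega$ of $G$ attached to the positive definite space $K^m$ and the trivial splitting character. In the Schr\"odinger model on $m\times N$ matrices,
$$\omega(\mathbf m(a))\varphi(x)=|\det a|^{m/2}\varphi(xa),$$
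and $\mathbf n(b)$ multiplies $\varphi(x)$ by the additive character at $\tr(bx^*x)$.

\begin{lemma}\label{theta}
There is a modular form $\Theta$ of level $G(\widehat\Z)$ and scalar weight $(t_0,\dots,t_0)$, with $t_0>0$, such that $\|\Theta-1\|\leq|2|_2$.
\end{lemma}
\begin{proof}
The Hermitian space $K^4$ is split at every finite place $v$. It therefore contains an $\cO_K\otimes\Z_v$-lattice which is self-dual for the trace form; we take the standard lattice when $v$ is unramified in $K$. Let $\varphi_v$ be the characteristic function of its $N$-th power. This is an eigenvector of $G(\Z_v)$, and a fixed vector when $v$ is unramified.

The theta series of $\varphi=\otimes\varphi_v$ has weight $(2,\dots,2)$ and coefficients $\sum_{x^*x=\beta}\omega(g)\varphi(x)$. Let $g\in\mathcal G$. By the Iwasawa decomposition, $\omega(g)\varphi$ is an even function with $2$-integral values, and $\omega(g)\varphi(0)$ is a ratio of odd integers times a root of unity of bounded order. Pairing $x$ with $-x$ shows that the coefficients with $\beta\neq0$ are divisible by $2$. A suitable power of this theta series is the required form.
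\end{proof}

\subsection{Parameters and Galois representations}\label{galois}
Mok \cite[Theorem 2.5.1]{Mok} attaches to an irreducible representation $\tau_v$ of $G(\Q_v)$ an $L$-parameter, compatibly with unitary induction of tempered representations and with the Langlands classification. By standard base change we view it as a $2N$-dimensional parameter $\phi_{\tau,\fv}$ of $K_\fv$, for $\fv\mid v$. When $v$ splits, the two parameters are dual to each other. We put $\mu(\tau_v)=\mu(\phi_{\tau,\fv})$. The representation $\phi_{\tau,\fv}^{ss}$ is the one attached to the cuspidal support of $\tau_v$ (M\oe glin \cite{Moe}; see also \cite{Pe}).

Every discrete automorphic representation of $G$ has an Arthur parameter $\boxplus_j\Pi_j[d_j]$, with $\Pi_j$ conjugate self-dual and cuspidal \cite[Theorem 2.5.2]{Mok}. Applying \cite[Theorem 2.1.1]{BLGGT} and \cite{Ca1,Ca2} to twists of the $\Pi_j$ gives the following; see \cite[\S9]{FP}.

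\begin{theorem}\label{representations}
Let $\tau$ occur in $S_\kappa(\cK)$, where $\kappa_N\geq N$. There is a continuous semisimple representation
$$r_\tau=\bigoplus_j r_j\otimes(1\oplus\eps\oplus\dots\oplus\eps^{d_j-1}):G_K\to\GL_{2N}(\overline\Q_2)$$
with the following properties.
\begin{enumerate}
\item It is unramified above the odd primes at which $K$ and $\tau$ are unramified.
\item It is de Rham at $\mathfrak p$ and $\bar{\mathfrak p}$, with weights $\frac12\pm(\kappa_i-i+\frac12)$.
\item $\WD(r_\tau|_{G_{K_\fv}})^{ss}\cong\phi_{\tau,\fv}^{ss}\otimes|\cdot|^{1/2}$ for every $\fv$ above a split prime.
\item If all $d_j$ equal $1$, then $\tau$ is tempered at every finite place, and the Frobenius semisimplification of $\WD(r_\tau|_{G_{K_\fv}})$ is $\phi_{\tau,\fv}\otimes|\cdot|^{1/2}$ for every finite $\fv$.
\end{enumerate}
\end{theorem}

\subsection{Smith's theorem}\label{smithsection}
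Let $(\Pi,T)$ be a symplectic pair, and let $S$ consist of $2$, $\infty$ and the ramified primes. Since $\Pi$ is tempered, local duality and the Euler characteristic formula show that the cohomology of $V$ over any finite extension of $\Q_v$ vanishes for odd $v$.

For a character $\chi$ of $G_{\Q_v}$ with $\chi^2=1$, let $H^1_f(\Q_v,T\otimes\chi)$ be the preimage of $H^1_f(\Q_v,V\otimes\chi)$, and let $L_v(\chi)$ be its image in $H^1(\Q_v,\Tb)$. This subspace is its own annihilator under the Tate pairing \cite{BK}. For $v\neq2$ it is the kernel of
$$H^1(\Q_v,\Tb)\to H^1(\Q_v,(V/T)\otimes\chi).$$
Let $s(d)$ be the dimension of the subgroup of $H^1(\Q,\Tb)$ cut out by the spaces $L_v(\chi_d)$.

\begin{theorem}[{\cite[Theorem 2.14]{Sm2}}]\label{smith}
Under parts (2) and (3) of Assumptions \ref{assumptions}, almost all $d$ satisfy
$$h(d)\leq1\qquad\text{and}\qquad h(d)\equiv s(d)-\dim\Tb^{\overline G}\pmod 2 .$$
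\end{theorem}
\begin{proof}
We check that $V/T$, with the Bloch--Kato local conditions, is in the alternating case \cite[Case 2.13]{Sm2} for every choice of local twists at $S$.

The pairing gives the alternating structure. For $g$ acting trivially on $\Tb$, Smith's connecting map is $(g-1)/2$. So by (3), the identity is the only equivariant automorphism of $\Tb$ commuting with the connecting maps. A universal Selmer element vanishes on every procyclic subgroup, so it is inflated from $H^1(\overline G,\Tb)=0$. The inequality in (3) shows that no proper non-zero submodule of $\Tb$ is cofavored. The logarithm to base $2$ of the Tamagawa ratio attached to $T'/T$ is
$$\sum_{v\mid d,\ v\notin S}\bigl(\dim(T'/2T')^{\Frob_v}-\dim\Tb^{\Frob_v}\bigr).$$
By Chebotarev's theorem and the Tur\'an--Kubilius inequality, this is negative for almost all $d$. Thus almost all twists are favored.

Smith's theorem now says that the sequence of $2^k$-Selmer ranks, $k\geq1$, converges in total variation to a Markov chain. The chain passes from $j$ to the nullity of a uniformly random alternating $j\times j$ matrix over $\F_2$. It preserves parity and is almost surely absorbed at $0$ or $1$. The limit of the sequence of ranks is $h(d)$. Its first term is $s(d)-\dim\Tb^{\overline G}$ as soon as $d$ has a prime factor outside $S$, because the invariants of $(V/T)\otimes\chi_d$ are then killed by $2$.
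\end{proof}

\section{Proof of the Main Theorem}\label{proof}

In Sections \ref{cusp}--\ref{lattice} we keep the hypotheses of Theorem \ref{converse} and suppose that $L(\frac12,\Pi_K)=0$. The irreducibility of $V|_{G_K}$ implies that $\Pi_K$ is cuspidal. Put $a=a_1+\dots+a_n$, and fix the weight
$$\kappa_i=a_i+i-\tfrac12\quad(1\leq i\leq n),\qquad\kappa_N=n .$$
Thus $A(\kappa)=a-\frac12$.

\subsection{A cusp form with Eisenstein eigenvalues}\label{cusp}

\begin{proposition}\label{form}
There is a cuspidal representation $\sigma$ of $G$, with $\sigma_\infty$ the lowest weight module of weight $\kappa$, such that $\phi_{\sigma,\fv}$ is the sum of $|\cdot|^{1/2}$, $|\cdot|^{-1/2}$ and the parameter of $\Pi_{K,\fv}$ for every $\fv$. For a suitable $\cK$, it contains a non-zero $F\in S_\kappa(\cK)$ with $UF=\alpha F$, where
$$|\alpha|_2=1,\qquad|\alpha|_\infty=2^{2a}.$$
\end{proposition}
\begin{proof}
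The representation $\Pi_K$ is conjugate symplectic, by its archimedean parameter \cite[\S2.5]{Mok}. For each $v$ choose $\pi_v$ in the corresponding tempered packet of $U(n,n)(\Q_v)$. We take $\pi_v$ unramified for almost all $v$, and $\pi_\infty$ in the holomorphic discrete series. Let $P\subset G$ be the stabilizer of an isotropic line. Let $\sigma_v$ be the Langlands quotient of $\Ind_P^G(|\cdot|^{1/2}\otimes\pi_v)$, and put $\sigma=\otimes\sigma_v$.

\emph{Automorphy.} Consider the Arthur parameter $\psi=\Pi_K[1]\boxplus 1[2]$. Its component group has order two. It is generated by the element $x$ which acts by $1$ on the first summand and by $-1$ on the second. Arthur's sign character takes $x$ to the root number of $\Pi_K$, which is $1$.

Each $\sigma_v$ belongs to the $L$-packet attached to $\psi_v$. By \cite[Proposition 8.4.1]{Mok} it lies in the Arthur packet, and its character factors through the component group of its $L$-parameter. The image of $x$ in that group is trivial, since $x$ lies in the connected central torus dual to the $\GL_1$-factor of $P$. So every local character is trivial on $x$. By the multiplicity formula \cite[Theorem 2.5.2]{Mok}, $\sigma$ occurs in the discrete spectrum.

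\emph{Cuspidality.} Suppose that $\sigma$ is residual. Compare its Satake parameters with those of its cuspidal support, using the uniqueness of isobaric decompositions. Since $\Pi_K$ is conjugate self-dual and occurs only once, the support must be $|\cdot|^{\pm1/2}\otimes\pi'$ on the Levi factor of $P$, where $\pi'$ has parameter $\Pi_K$. By Langlands' theory \cite{MW}, the intertwining operator on $\Ind_P^G(|\cdot|^s\otimes\pi')$ then has a pole at $s=\frac12$.

On a factorizable vector, this operator is a product of local operators at a finite set $\Sigma$ of places, multiplied by
$$\frac{L^\Sigma(s,\Pi_K)\,\zeta^\Sigma(2s)}{L^\Sigma(s+1,\Pi_K)\,\zeta^\Sigma(2s+1)} .$$
The local operators are holomorphic for $\Re(s)>0$ because $\pi'$ is tempered. The zero of $L(s,\Pi_K)$ cancels the simple pole of $\zeta(2s)$. So there is no pole, and $\sigma$ is cuspidal.

\emph{The archimedean component.} Let $\varrho$ be the representation of the compact group $U(2n)$ with highest weight
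$$(\kappa_1-n,\dots,\kappa_n-n,\ n-\kappa_n,\dots,n-\kappa_1).$$
By \cite{KV}, its theta lift to $U(n,n)$ is the lowest weight module of weight $(\kappa_1,\dots,\kappa_n)$, which is $\pi_\infty$. Its theta lift $\vartheta$ to $U(N,N)$ is the irreducible lowest weight module of weight $\kappa$.

Restrict Schwartz functions on $2n\times N$ matrices to the matrices whose first column is zero. This gives a $P$-equivariant surjection $\vartheta\to|\cdot|^n\otimes\pi_\infty$. The modulus character of $P$ is $|\cdot|^{2n+1}$, so $\vartheta$ embeds in $\Ind_P^G(|\cdot|^{-1/2}\otimes\pi_\infty)$. The only irreducible subrepresentation of the latter is $\sigma_\infty$. Hence $\sigma_\infty=\vartheta$.

\emph{The component at $2$.} The representation $\sigma_2$ is irreducibly induced from $\Pi_2\otimes 1_{\GL_2}$, and $\Pi_2$ is a unitary principal series. Write the parameter of $\Pi_2$ as $\phi^+\oplus\phi^-$, where $\phi^+\otimes|\cdot|^{1/2}=\WD(V^+)^{ss}$. By the geometric lemma, the Jacquet module of $\sigma_2$ has a constituent with
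$$\phi'=\phi^+\oplus|\cdot|^{-1/2},\qquad\phi''=\phi^-\oplus|\cdot|^{1/2}.$$
Since $\det\phi^+\det\phi^-=1$, formula \eqref{eigenvalue} gives the eigenvalue $\alpha=(2^a\det\phi^+(2))^2$ once $r$ is large. By \eqref{character}, $2^a\det\phi^+(2)$ is a value of the Galois character $\det V^+$, so it is a $2$-adic unit. Finally $|\det\phi^+(2)|_\infty=1$.
\end{proof}

Fix $F$ and $\cK$. Let $S_1$ be a finite set of primes containing $2$, outside which $K$ and $\Pi$ are unramified and $\cK_v=G(\Z_v)$.

\subsection{Congruences with cusp forms of large weight}\label{congruences}

\begin{lemma}\label{projector}
For each odd $v\in S_1$, the Hecke algebra of $(G(\Q_v),\cK_v)$ contains an element $\Xi_v$ which acts as the identity on $\sigma_v^{\cK_v}$, and as zero on $\tau_v^{\cK_v}$ for every irreducible tempered $\tau_v$ with $\mu(\tau_v)>\mu(\sigma_v)$.
\end{lemma}
\begin{proof}
Consider the discrete series representations $\delta$ of standard Levi subgroups for which $(\Ind\delta)^{\cK_v}\neq0$ and the constituents of $\Ind\delta$ have $\mu>\mu(\sigma_v)$. By Harish-Chandra's finiteness theorem they form finitely many orbits under unramified twisting. Twist one representative of each orbit by the universal unramified character, induce, and take $\cK_v$-invariants. Let $\mathcal M$ be the direct sum of the resulting modules. It is finitely generated over the Bernstein center.

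Let $\mathcal I$ be the annihilator of $\mathcal M$ in the Hecke algebra. This two-sided ideal kills all the $\tau_v^{\cK_v}$ in the statement. If it does not kill $\sigma_v^{\cK_v}$, then it maps onto $\operatorname{End}(\sigma_v^{\cK_v})$ and we are done.

Suppose it does. The quotient of the Hecke algebra by $\mathcal I$ embeds in a finite power of $\mathcal M$, so $\sigma_v^{\cK_v}$ is a subquotient of $\mathcal M$. By the Artin--Rees lemma, it is a subquotient of $\mathcal M/\mathfrak m^j\mathcal M$ for some $j$ and some maximal ideal $\mathfrak m$ of the center. Hence $\sigma_v$ is a subquotient of $\Ind(\delta\otimes\eta)$ for one of our $\delta$ and a complex unramified character $\eta$. Let $\phi$ be the $2N$-dimensional parameter attached to $\delta\otimes\eta$, so that $\mu(\phi)>\mu(\sigma_v)$.

For any parameter written as $\bigoplus\phi_j\otimes|\cdot|^{s_j}$, with $\phi_j$ tempered and $s_j$ real, put $\mathsf e=\sum s_j^2\dim\phi_j$. Then $\mathsf e+\mu$ is the sum of the squares of the real exponents of the underlying Weil representation. By Section \ref{galois}, $\mathsf e+\mu$ takes the same value on $\phi$ and on $\phi_{\sigma,\fv}$. The Langlands exponent of a constituent of a standard module is dominated by the exponent of that module \cite[XI.2.13]{BW}, so $\mathsf e(\phi_{\sigma,\fv})\leq\mathsf e(\phi)$. Therefore $\mu(\sigma_v)\geq\mu(\phi)$, a contradiction.
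\end{proof}

\begin{proposition}\label{sequence}
Put $t_k=2^kt_0$. For all large $k$ there is a cuspidal representation $\tau_k$ occurring in $S_{\kappa+t_k}(\cK)$, with a unit eigenvalue $\alpha_k$ of $U$, such that:
\begin{enumerate}
\item $\alpha_k\to\alpha$ in the $2$-adic topology;
\item $\tr r_{\tau_k}\to\tr V+1+\eps$ uniformly on $G_K$;
\item if $v\in S_1$ is odd and $\tau_{k,v}$ is tempered, then $\mu(\tau_{k,v})\leq\mu(\sigma_v)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The form $F\Theta^{2^k}$ is cuspidal of weight $\kappa+t_k$, and $\|F\Theta^{2^k}-F\|\leq|2|_2^k\|F\|$ by Lemma \ref{theta}. Since $U^{j!}F\to F$ and $U$ has norm at most $1$, the same estimate holds for $e(F\Theta^{2^k})$. The operator $\Xi=\prod\Xi_v$ fixes $F$, and its norm is bounded independently of the weight. So the forms
$$F_k=\Xi\,e(F\Theta^{2^k})$$
satisfy $\|F_k-F\|\to0$. Each $F_k$ lies in the sum $\mathcal S_k$ of those spaces $e\tau_f^\cK\subset S_{\kappa+t_k}(\cK)$ on which $\Xi\neq0$. All these $\tau$ satisfy (3). By Lemma \ref{bounded}, $\dim\mathcal S_k\leq B$ for a constant $B$.

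For $\fv$ above a split prime $v\notin S_1$, let $\mathsf T_\fv$ be the Hecke operator of $\operatorname{diag}(v,1,\dots,1)\in\GL_{2N}(K_\fv)$. Let $\mathbb T$ be the commutative ring generated over $\Z$ by these operators and $U$. Its elements have norm at most $1$, and it acts on $F$ through a character $\lambda$. Put its action on $\mathcal S_k$ in triangular form, with diagonal characters $\lambda_1,\lambda_2,\dots$. For any choice of $x_i\in\mathbb T$, the product $\prod_i(x_i-\lambda_i(x_i))$ kills $F_k$. Hence
$$\|F\|\prod_i|\lambda(x_i)-\lambda_i(x_i)|_2\leq\|F-F_k\| .$$
It follows that for some $i$,
$$\sup_{x\in\mathbb T}|\lambda(x)-\lambda_i(x)|_2\leq\bigl(\|F-F_k\|/\|F\|\bigr)^{1/B}.$$
Let $\tau_k$ be a representation in $\mathcal S_k$ which carries $\lambda_i$, and put $\alpha_k=\lambda_i(U)$. This gives (1). The eigenvalues of $\mathsf T_\fv$ on $\tau_k$ and on $\sigma$ are $v^N$ times the traces of $\Frob_\fv$ on $r_{\tau_k}$ and on $V\oplus1\oplus\eps$. These Frobenius classes are dense in the Galois group of the maximal extension of $K$ unramified outside $S_1$, which gives (2).
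\end{proof}

Write $r_k=r_{\tau_k}$. Let $s=a+n/2$, which is the sum of the Hodge--Tate weights of $V^+$.

\begin{lemma}\label{ordinary}
For $\fv\mid2$, the representation $r_k|_{G_{K_\fv}}$ has a subrepresentation $r_{k,\fv}^+$ of dimension $N$ whose Hodge--Tate weights are all at least $t_k$. Moreover
$$\det r^+_{k,\fv}(x)=x^{s+Nt_k}\quad(x\in1+2^r\Z_2),\qquad \det r^+_{k,\mathfrak p}(2)\,\det r^+_{k,\bar{\mathfrak p}}(2)=\alpha_k .$$
\end{lemma}
\begin{proof}
Put $A_k=A(\kappa+t_k)$. The $N$ positive weights of $r_k$ have sum $A_k+N/2=s+Nt_k$, and the least of them is $t_k$. Write $\alpha_k$ in the form \eqref{eigenvalue}. By \eqref{character}, $\det\phi'(2)\det\phi''(2)$ is a value of $\det r_k$, so it is a unit. As $\alpha_k$ is also a unit, so are $2^{A_k}\det\phi'(2)$ and $2^{A_k}\det\phi''(2)^{-1}$.

The Frobenius slopes of $\phi'\otimes|\cdot|^{1/2}$ therefore add up to $-(A_k+N/2)$. This is the sum of the $N$ smallest Hodge numbers of $D_{\mathrm{pst}}(r_k|_{G_{K_{\mathfrak p}}})$. So the Newton polygon meets the Hodge polygon at the middle vertex of the latter. It follows that these $N$ slopes are strictly smaller than the others, and that they define a weakly admissible subobject. Let $r^+_{k,\mathfrak p}$ be the corresponding subrepresentation. At $\bar{\mathfrak p}$, argue in the same way with the dual of $\phi''$. The two formulas now follow from \eqref{character}.
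\end{proof}

\subsection{Proof of Theorem \ref{converse}}\label{lattice}

\begin{proof}
\emph{Step 1: passage to a limit.} Conjugate each $r_k$ into $\GL_{2N}(\overline\Z_2)$. For large $k$ the semisimplified reduction of $r_k$ is independent of $k$. Let $\Gamma$ be the Galois group over $K$ of the maximal pro-$2$ extension, unramified outside $S_1$, of the splitting field of this reduction. Then $V$, $\eps$ and these $r_k$ factor through $\Gamma$. The group $\Gamma$ is topologically finitely generated and has an open pro-$2$ subgroup.

Fix a non-principal ultrafilter on the set of $k$; ``most $k$'' will refer to it. Let $\mathbf F$ be the ultrapower of $\overline\Q_2$, and let $\cO\subset\mathbf F$ be the subring represented by bounded sequences. This is a valuation ring of an algebraically closed field, so it is henselian. Its residue field $\mathbf k$ contains $\overline\Q_2$ and carries the absolute value $\lim|x_k|_2$.

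The $r_k$ define a homomorphism $\mathbf r:\Gamma\to\GL_{2N}(\cO)$, and the $r^+_{k,\fv}$ define $G_{K_\fv}$-stable subspaces $\mathbf r_\fv^+\subset\mathbf F^{2N}$. By the \emph{residual constituents} of a subquotient of $\mathbf F^{2N}$ we mean the constituents over $\mathbf k$ of the reduction of any finitely generated stable lattice. By Proposition \ref{sequence}, those of $\mathbf r$ are $V$, $1$ and $\eps$.

\emph{Step 2: the filtration at $2$.} We claim that for $\fv\mid2$:
\begin{equation}\label{filtration}
\begin{gathered}
\text{the residual constituents of $\mathbf r_\fv^+$ are those of $V^+\oplus1$,}\\
\text{and those of $\mathbf r/\mathbf r_\fv^+$ are those of $V/V^+\oplus\eps$.}
\end{gathered}
\end{equation}
Let $Y_\fv$ be the sum of the residual constituents of $\mathbf r^+_\fv$. It is an $N$-dimensional sum of constituents of $(V\oplus1\oplus\eps)|_{G_{K_\fv}}$. Since $t_k\to0$ in $\Z_2$, Lemma \ref{ordinary} shows that $\det Y_\fv$ has Hodge--Tate weight $s$, and that $\det Y_{\mathfrak p}(2)\det Y_{\bar{\mathfrak p}}(2)=\alpha$.

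The Frobenius eigenvalues on the Weil--Deligne representations of $1$, $V$ and $\eps$ have complex absolute values $1$, $2^{-1/2}$ and $2^{-1}$ respectively. So \eqref{character} gives
$$|\det Y_\fv(2)|_\infty\leq2^{s-n/2}=2^a ,$$
with equality exactly when $Y_\fv$ contains $1$ and does not contain $\eps$. Since $|\alpha|_\infty=2^{2a}$, equality holds at both places. The rest of $Y_\fv$ comes from $V$, has dimension $n$, and has weights adding up to $s$. It must therefore consist of the constituents of $V^+$. This proves \eqref{filtration}.

Note that $V^+$, $V/V^+$, $1$ and $\eps$ have pairwise no constituent in common on $G_{K_\fv}$. They are distinguished by their Hodge--Tate weights and by the absolute values just listed.

\emph{Step 3: $\mathbf r$ has no stable line with trivial reduction.} By \eqref{filtration}, such a line would lie in both $\mathbf r^+_{\mathfrak p}$ and $\mathbf r^+_{\bar{\mathfrak p}}$. As $\Gamma$ is topologically finitely generated, $r_k$ would then contain, for most $k$, a character of $G_K$ with both Hodge--Tate weights at least $t_k$. This character comes from an algebraic Hecke character. For $\fv$ above a split prime $v\notin S_1$, its value at $\Frob_\fv$ has complex absolute value at most $v^{-t_k}$. But $\tau_{k,v}$ is unitary and unramified, so every eigenvalue of $r_k(\Frob_\fv)$ has absolute value at least $v^{-N}$. This is a contradiction for large $k$.

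It follows that, for most $k$, all the integers $d_j$ in the Arthur parameter of $\tau_k$ equal $1$. Otherwise $\mathbf r$ would contain $\mathbf r'\oplus(\mathbf r'\otimes\eps)$ for some $\mathbf r'\neq0$, and the list $V,1,\eps$ would force $\mathbf r'$ to be a line with trivial reduction. Thus Theorem \ref{representations}(4) and Proposition \ref{sequence}(3) apply for most $k$.

\emph{Step 4: a non-split extension.} Fix finitely many topological generators of $\Gamma$. By Nakayama's lemma, $\overline\Z_2[r_k(\Gamma)]$ is spanned by the words of length at most $4N^2$ in them. Hence every $\mathbf r(g)$ is a combination of these finitely many words, with coefficients represented by sequences in $\overline\Z_2$. In particular $\mathcal A=\cO[\mathbf r(\Gamma)]$ is a finite $\cO$-algebra.

The algebra $\mathcal A$ maps onto $\operatorname{End}_{\mathbf k}(V\otimes\mathbf k)\times\mathbf k\times\mathbf k$. Since $\cO$ is henselian, the idempotent belonging to the trivial character lifts to an idempotent $\mathbf e\in\mathcal A$. It has rank one. Choose $y\neq0$ in its image, and put $R=\mathcal Ay\otimes_\cO\mathbf k$.

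The constituents of $R$ are among $V,1,\eps$, each occurring at most once. Since $R$ is generated by a vector fixed by $\mathbf e$, its only simple quotient is $1$. By Step 3, $\dim R>1$. Hence $R$ has a quotient $X$ which is a non-split extension
$$0\to Y\otimes_{\Q_2}\mathbf k\to X\to\mathbf k\to0,\qquad Y=V\ \text{ or }\ Y=\Q_2(1).$$

Let $c$ be a cocycle representing $X$. It is bounded, by the first paragraph of this step. We check that it is continuous. Modulo $2^j$ times a stable lattice containing its values, $c$ restricts on a small open pro-$2$ subgroup $\Gamma'$ to a homomorphism into an abelian group killed by $2^j$. The abstract subgroup $(\Gamma')^{2^j}[\Gamma',\Gamma']$ is open because $\Gamma'$ is topologically finitely generated. Continuity follows.

The values of $c$ on the generators lie in $Y\otimes\mathbf k_0$ for a finite-dimensional $\Q_2$-subspace $\mathbf k_0\subset\mathbf k$, and hence so do all its values. Applying a suitable $\Q_2$-linear functional $\mathbf k\to\Q_2$, we obtain a continuous cocycle $c_0$ with non-zero class in $H^1(\Gamma,Y)$.

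\emph{Step 5: local conditions.} For $\fv\mid2$, let $X^+$ be the image in $X$ of $\mathcal Ay\cap\mathbf r_\fv^+$. By \eqref{filtration}, $X^+$ maps onto the quotient $\mathbf k$, and its constituents are among those of $V^+\oplus1$.

Suppose that $Y=\Q_2(1)$. Then $X^+$ splits the extension over $K_\fv$, so $c_0$ is locally trivial above $2$. Now let $\fv$ lie above an odd $v\in S_1$. The $\tau_{k,v}$ belong to finitely many Bernstein components. So we can choose $\gamma\in I_\fv$, with non-trivial image in the maximal pro-$2$ quotient of $I_\fv$, which acts unipotently on $V$ and on most $r_k$. By Step 3,
$$\mu(\mathbf r(\gamma))\leq\mu(\sigma_v)=\mu(\gamma|V).$$
On the other hand, $X\oplus V$ is obtained from $\mathbf r$ by passing to graded spaces and reducing lattices. Hence
$$\mu(\gamma|X)+\mu(\gamma|V)\leq\mu(\mathbf r(\gamma)).$$
So $\gamma$ acts trivially on $X$, and $c_0$ is unramified at $\fv$. By Kummer theory, the class of $c_0$ lies in $\cO_K^\times\otimes\Q_2=0$. This is a contradiction.

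Therefore $Y=V$. For $\fv\mid2$ we have $X^+\cap(V\otimes\mathbf k)\subset V^+\otimes\mathbf k$. So $c_0$ dies in $H^1(K_\fv,V/V^+)$ and comes from $H^1(K_\fv,V^+)$. Since the weights of $V^+$ are positive, the latter group equals $H^1_g(K_\fv,V^+)$. Since no Frobenius eigenvalue of $V$ has absolute value $1$, we have $H^1_g(K_\fv,V)=H^1_f(K_\fv,V)$; for both facts see \cite[\S3]{BK}. At the other places $H^1(K_\fv,V)=0$. Thus $c_0$ defines a non-zero element of $H^1_f(K,V)$.
\end{proof}

\subsection{Parity of $2$-Selmer ranks}\label{parity}
We now work under Assumptions \ref{assumptions}, with the notation of Section \ref{smithsection}. Fix a refinement $Q$, chosen as in (4a) if we are in that case. We use the method of quadratic forms of Poonen--Rains \cite{PR} and Klagsbrun--Mazur--Rubin \cite{KMR}; see also \cite{Mo}.

Define a group with Galois action by
$$H=\{(x,z)\in T\times\Z_2(1):z\equiv Q(x)\bmod2\},\qquad(x,z)(x',z')=(x+x',z+z'+\langle x,x'\rangle).$$
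Its quotient $\overline H$ by $2T\times4\Z_2(1)$ is a central extension of $\Tb$ by $\F_2$, whose commutator pairing is $\langle\ ,\ \rangle$ mod $2$. The automorphism $(x,z)\mapsto(-x,z)$ is trivial on $\overline H$, so $\overline H$ is unchanged by quadratic twisting. The connecting maps
$$Q_v:H^1(\Q_v,\Tb)\to H^2(\Q_v,\F_2)=\F_2$$
are quadratic forms whose polar forms are the Tate pairings \cite[\S2]{PR}. By reciprocity, their sum vanishes on global classes.

Call a subspace \emph{Lagrangian} if it is its own annihilator and the quadratic form vanishes on it. For Lagrangians put $\delta(L,L')=\dim L/(L\cap L')$. Recall that
\begin{equation}\label{triangle}
\delta(L,L')+\delta(L',L'')\equiv\delta(L,L'')\pmod2 .
\end{equation}

Each $L_v(\chi)$ is Lagrangian. Indeed, let $x\in H^1_f(\Q_v,T\otimes\chi)$. The obstruction to lifting $x$ to the twist of $H$ lies in $H^2(\Q_v,2\Z_2(1))$, and its image in $H^2(\Q_v,\Z_2(1))$ is $\pm x\cup x=0$. The latter group is torsion-free, so the obstruction vanishes.

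\begin{lemma}\label{steinberg}
In case (4a), put $m(\chi)=1$ if $\chi=\nu$, and $m(\chi)=0$ otherwise. Then for all characters $\chi,\chi'$ of $G_{\Q_q}$ of order at most two,
$$\delta(L_q(\chi),L_q(\chi'))\equiv m(\chi)+m(\chi')\pmod2 .$$
\end{lemma}
\begin{proof}
All cohomology in this proof is over $\Q_q$. The representation $V$ is uniserial, with graded pieces $\nu\eps^n,\dots,\nu\eps^{1-n}$ starting from the socle. Let $T_1$ be the saturated stable submodule of rank $n$, and put $V_1=T_1\otimes\Q_2$. Then $T_1$ is isotropic and $m(\chi)=\dim H^0((V/V_1)\otimes\chi)$.

Choose an isotropic complement $T_2$ on which $Q$ vanishes. For $t\geq0$ put
$$T^{(t)}=2^{-t}T_1\oplus T_2 .$$
This is a $G_{\Q_q}$-stable lattice. It carries the perfect pairing $2^t\langle\ ,\ \rangle$ and the invariant quadratic form $x_1+x_2\mapsto2^t\langle x_1,x_2\rangle\bmod2$, which is $Q$ when $t=0$. The constructions above are local, so they give a group $\overline H^{(t)}$ and Lagrangians $L^{(t)}(\chi)$.

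Let $B_1,B_2$ be the images of the two summands in $T^{(t)}/2T^{(t)}$. The map $x\mapsto(x,0)$ splits $\overline H^{(t)}$ equivariantly over $B_1$. If $t\geq1$, then $B_2$ is also stable, and the same is true over $B_2$. To see this, let $x\in T_2$ and write $gx=x_1+x_2$ with $x_i\in T_i$. Since $Q(gx)=0$, the number $\langle x_2,x_1\rangle$ is even. So in the product
$$(gx,0)=(x_2,0)\,(x_1,-2^t\langle x_2,x_1\rangle)$$
the last factor is trivial in $\overline H^{(t)}$. Consequently the image $M_i$ of $H^1(B_i)$ is Lagrangian for $i=1$, and also for $i=2$ if $t\geq1$.

Let $l_\chi(t)$ be the length of the finite group $H^0((V/T^{(t)})\otimes\chi)$. The quotients of $V/T^{(t)}$ by $B_1$ and $B_2$ are isomorphic to $V/T^{(t+1)}$ and $V/T^{(t-1)}$. The preimage of $L^{(t)}(\chi)$ in $H^1(B_i)$ is the kernel of $H^1(B_i)\to H^1((V/T^{(t)})\otimes\chi)$. So the long exact sequences give, up to terms independent of $\chi$,
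$$\dim L^{(t)}(\chi)\cap M_1=l_\chi(t+1)-l_\chi(t),\qquad\dim L^{(t)}(\chi)\cap M_2=l_\chi(t-1)-l_\chi(t).$$
Put $l=l_\chi+l_{\chi'}$. By \eqref{triangle}, $\delta(L^{(t)}(\chi),L^{(t)}(\chi'))$ is congruent mod $2$ to $l(t+1)-l(t)$ for $t\geq0$, and also to $l(t)-l(t-1)$ for $t\geq1$. Its parity is therefore independent of $t$.

It remains to take $t$ large. Let $\partial$ be the connecting map on $H^0$ for the submodule $(V_1/T_1)\otimes\chi$ of $(V/T)\otimes\chi$. Its source has corank $m(\chi)$ and its kernel is finite. The corresponding map for $T^{(t)}$ is $2^t\partial$. Hence $l_\chi(t+1)-l_\chi(t)=m(\chi)$ for large $t$.
\end{proof}

\begin{proposition}\label{relative}
Let $d,d'\in\cD$, and suppose that $D=dd'$ is a square in $\Q_v$ for all $v\in S\setminus\{q,\infty\}$. Write $\chi,\chi'$ for the components of $\chi_d,\chi_{d'}$ at $q$. Then
$$(-1)^{s(d)+s(d')}=w(d)w(d')=\sgn(D)^n\cdot
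\begin{cases}(-1)^{m(\chi)+m(\chi')}&\text{in case (4a)},\\ \chi\chi'(q)&\text{in case (4b)}.\end{cases}$$
\end{proposition}
\begin{proof}
We first compute the root numbers. The local root numbers of the two twists agree at $S\setminus\{q\}$, since $\Pi_\infty\otimes\sgn\cong\Pi_\infty$. At $v\notin S$ their ratio is $\chi_{D,v}(-1)^n$, and the product of these ratios is $\sgn(D)^n\chi\chi'(-1)^n$. In case (4a), the root number of $\Pi_q\otimes\chi$ is $(\nu\chi)(-1)^n(-1)^{m(\chi)}$. In case (4b), $\chi$ and $\chi'$ are unramified and the conductor exponent is odd, so the ratio at $q$ is $\chi\chi'(q)$. This proves the second equality.

Let $\Sigma$ consist of $S$ and the primes dividing $D$. By Poitou--Tate duality, the global classes unramified outside $\Sigma$ have Lagrangian image in $\bigoplus_{v\in\Sigma}H^1(\Q_v,\Tb)$. As in \cite[Theorem 3.9]{KMR}, it follows from \eqref{triangle} that
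$$s(d)+s(d')\equiv\sum_v\delta_v\pmod2,\qquad\delta_v=\delta(L_v(\chi_d),L_v(\chi_{d'})).$$
The function $\Delta(g)=(-1)^{\dim\Tb^g}$ is a quadratic character of $G_\Q$, because it is the Dickson invariant on the orthogonal group of $Q$. We compare $\delta_v$ with the local symbol $\Delta_v(D)$.

If $v\in S\setminus\{q,\infty\}$, then $\delta_v=0$ and $\Delta_v(D)=1$.

Let $v\notin S$. For an unramified character, $L_v$ is the unramified subspace. For a ramified character, $L_v$ consists of the coboundaries of the halves of the elements $x\in\Tb^{\Frob_v}$. Such a cocycle takes the value $x$ on a generator of tame inertia, so $L_v$ is transverse to the unramified subspace. With \eqref{triangle}, this gives $(-1)^{\delta_v}=\Delta_v(D)$.

As a module for complex conjugation $c$, we have $T\cong\Z_2^j\oplus\Z_2(1)^j\oplus\Z_2[G_{\mathbb R}]^{n-j}$ for some $j$. The spaces $L_\infty(1)$ and $L_\infty(\sgn)$ are complementary, of dimension $j=\dim\Tb^c-n$. So $(-1)^{\delta_\infty}=\sgn(D)^n\Delta_\infty(D)$.

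The product formula now gives
$$(-1)^{s(d)+s(d')}=\sgn(D)^n\,(-1)^{\delta_q}\,\Delta_q(D).$$
In case (4a), $G_{\Q_q}$ preserves a Lagrangian subspace of $(\Tb,Q)$, so $\Delta_q=1$ and Lemma \ref{steinberg} finishes the proof. In case (4b), the group $(V/T)^{I_q}$ is divisible. So $L_q(\chi)$ and $L_q(\chi')$ both equal the unramified subspace, and $\delta_q=0$. Finally $\Delta_q$ is ramified and $D$ is a unit at $q$, so $\Delta_q(D)=\left(\frac Dq\right)=\chi\chi'(q)$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Partition $\cD$ according to the square classes of $d$ at $S\setminus\{q,\infty\}$, and fix one of the finitely many parts. Proposition \ref{relative} shows that on this part $w(d)$ depends only on the square classes at $q$ and $\infty$. It also shows that, for either sign of $d$, both values of $w(d)$ occur with positive density.

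Let $\cD_0$ be the set of $d$ in our part which satisfy the conclusion of Theorem \ref{smith}. Its complement in the part has density zero. By Proposition \ref{relative},
$$(-1)^{h(d)}w(d)\ \text{ is constant on }\cD_0 .$$
Since $h(d)\leq1$ on $\cD_0$, this set contains infinitely many $d'$ of each sign with $h(d')=0$.

Let $d\in\cD_0$ satisfy $h(d)=0$. Choose $d'\in\cD_0$ of the opposite sign with $h(d')=0$, such that $d'$ has a prime factor which lies outside $S$ and does not divide $d$. Put $K=\Q(\sqrt{dd'})$. This is an imaginary quadratic field in which $2$ splits. It is ramified at a prime where $V\otimes\chi_d$ is unramified, so $V\otimes\chi_d$ remains absolutely irreducible on $G_K$. The root number of $(\Pi\otimes\chi_d)_K$ is $w(d)w(d')=1$, and
$$\dim H^1_f(K,V\otimes\chi_d)=h(d)+h(d')=0 .$$
Theorem \ref{converse}, applied to $(\Pi\otimes\chi_d,T\otimes\chi_d)$, gives
$$L(\tfrac12,\Pi\otimes\chi_d)\,L(\tfrac12,\Pi\otimes\chi_{d'})\neq0 .$$
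In particular $w(d)=1$, so the constant above equals $1$. Hence $h(d)=(1-w(d))/2$ throughout $\cD_0$. We have just seen that the central value is non-zero for every $d\in\cD_0$ with $h(d)=0$. It vanishes when $w(d)=-1$, by the functional equation.
\end{proof}

\section{Concrete Applications of the Main Theorem}\label{applications}

\subsection{Application to symmetric cubes}

\begin{proof}[Proof of Corollary \ref{cube}]
Since $j(E)\notin\Z$, the curve has no complex multiplication. So the symmetric cube lift $\Pi$ is cuspidal \cite{KS}, and $V$ is absolutely irreducible by Serre's open image theorem. We take $T=\Sym^3(T_2E)(-1)$. Given a basis $x,y$ of $T_2E$, write its elements as cubic forms $f=\sum f_ix^{3-i}y^i$. The pairing
$$\langle f,f'\rangle=3(f_0f_3'-f_3f_0')-(f_1f_2'-f_2f_1')$$
is perfect. The form $Q(f)=f_0f_3+f_1f_2$ is a refinement, since it is the discriminant mod $2$. We check Assumptions \ref{assumptions}.

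For (1), choose $x$ to span the Tate module of the formal group at $2$, and let $V^+$ be the span of $x^3$ and $x^2y$. For (4a), let $q$ divide the denominator of $j(E)$; it is odd. Choose $x$ to span the stable line given by Tate's uniformization at $q$. Then $Q$ vanishes on the span of $x^3$ and $x^2y$.

The map $l\otimes l'\mapsto l\,l'^2$ is an isomorphism $E[2]\otimes E[2]\cong\Tb$. As $E[2]$ is projective for $\overline G=\GL_2(\F_2)$, so is $\Tb$. This gives (2).

If $g$ acts on $E[4]$ as $1+2A$, then $(g-1)/2$ acts on $\Tb$ as a scalar plus the derivation defined by $A$. This derivation is $A\otimes1$. An endomorphism commuting with all of these has the form $1\otimes A'$. If it also commutes with $\overline G$, it is a scalar. This is the first half of (3).

For the second half, write $\Tb=P\oplus P^\perp$, where $P$ is the fixed space of the elements of order $3$. The module $P^\perp$ is irreducible. The module $P$ is spanned by the two irreducible cubics, and its only stable line $I$ is spanned by $p=xy(x+y)$. So the proper non-zero submodules of $\Tb$ are $I$, $P$, $P^\perp$ and $I^\perp$. For such a submodule $B$, let $T_B$ be half of its preimage in $T$, and put
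$$D_B(g)=\dim(T_B/2T_B)^g-\dim\Tb^g .$$
The lattices $T_B$ and $2T_{B^\perp}$ are dual, so it suffices to treat $B=P$ and $B=I$. The function $D_B$ factors through $\GL_2(\Z/4)$, and we may ignore the Tate twist. Since $T_B/2T_B$ is an extension of $B$ by $\Tb/B$, we have $D_B(g)\leq0$ whenever $g$ has odd order mod $2$.

Let $B=P$. If $g$ has order $2$ mod $2$, it fixes a line in each of $P$ and $\Tb/P$, and a plane in $\Tb$. So $D_P\leq0$ everywhere. For $g=1+2A$, the image of $(g-1)(p/2)$ in $\Tb/B$ is that of $Ap$. Taking $A=x\partial_y$ gives $Ap=x^3\notin P$, and hence $D_P(g)<0$. So $D_P$ has negative mean.

Let $B=I$. The derivations $x\partial_y$, $y\partial_x$, $x\partial_x$ send $p$ to $x^3$, $y^3$, $xy^2$, which form a basis of $\Tb/I$. Thus $D_I(g)=-1$ for a proportion $7/8$ of the $g\equiv1\bmod2$. Now let $g$ have order $2$ mod $2$. After conjugation,
$$gx=\alpha x+\beta y,\qquad gy=\gamma x+\delta y,\qquad\text{with $\beta$ even and $\alpha,\gamma,\delta$ odd.}$$
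The image of $g-1$ on $\Tb/I$ is spanned by $x^3$. So $D_I(g)=1$ if $(gp-p)/2$ lies in the span of $x^3$ and $p$ modulo $2$, and $D_I(g)=0$ otherwise. The coefficient of $y^3$ in $gp$ is congruent to $\beta$ mod $4$. When $4\mid\beta$, the coefficients of $x^2y$ and $xy^2$ differ by $\alpha\delta(\alpha+2\gamma-\delta)$ mod $4$. Hence $D_I(g)=1$ exactly when $4\mid\beta$ and $\alpha\not\equiv\delta\bmod4$, which holds for a quarter of these $g$. The mean of $D_I$ is therefore at most
$$-\frac16\cdot\frac78+\frac12\cdot\frac14=-\frac1{48}.$$
This proves (3), and Theorem \ref{main} applies.
\end{proof}

\begin{example}
Let $E$ be the curve $y^2+xy+y=x^3-x^2$, with discriminant $-53$ and $j(E)=3375/53$. It has good ordinary reduction at $2$ and non-split multiplicative reduction at $53$. The $2$-division polynomial $4x^3-3x^2+2x+1$ is irreducible, and neither $53$ nor $-53$ is a square. The $53$-adic valuation shows that $j(E)$ is not of the form $-4t^3(t+8)$ with $t\in\Q$. By \cite{DD}, the mod $4$ representation is surjective.

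The local root number of $\Sym^3E\otimes\chi_d$ is $-1$ at $\infty$ and $+1$ at every prime other than $53$. At $53$ it is $-1$ exactly when $\left(\frac d{53}\right)=-1$. Hence $L(\Sym^3E\otimes\chi_d,2)\neq0$ for almost all $d$ with $\left(\frac d{53}\right)=-1$, and it vanishes for all other $d$. The non-vanishing twists have density $53/108$ among the squarefree integers.
\end{example}

\subsection{Application to residually irreducible representations}

\begin{proof}[Proof of Corollary \ref{half}]
Parts (1)--(3) of Assumptions \ref{assumptions} are immediate. Since the conductor exponent at $q$ is $1$ and $V$ is symplectic, a generator of tame inertia acts as a transvection. It is non-trivial on $\Tb$, so its fixed spaces on $V$ and on $\Tb$ both have dimension $2n-1$. This gives (4b). By Proposition \ref{relative}, $w(d)=1$ for half of the $d\in\cD$.
\end{proof}

\begin{remark}
The two conditions on $\overline G$ in Corollary \ref{half} hold when $\overline G=S_{2n+1}$ acts on the vectors of even weight in $\F_2^{2n+1}$; the vanishing of $H^1$ follows from Shapiro's lemma. For $n=2$, the corollary concerns the spinor $L$-functions of paramodular Siegel eigenforms of general type and weight at least $3$.
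\end{remark}

\subsection{Application to $L$-functions of large degree}

\begin{proof}[Proof of Corollary \ref{large}]
Choose an integer $b$ prime to $2\ell$ with $(4b)^{\ell-1}\not\equiv1\bmod\ell^2$. Let $J$ be the Jacobian of $y^2+y=bx^\ell$. It has good reduction at $2$ and complex multiplication by $M=\Q(\mu_\ell)$. Its Tate module is free of rank one over $R=\cO_M\otimes\Z_2$, and the semilinear action of $G_\Q$ is given by a cocycle $c:G_\Q\to R^\times$.

Let $\theta\in\Z[\Gal(M/\Q)]$ be divisible by $\#(R/2R)^\times$. Define $T$ to be $T_2J$ with the action given by the cocycle $c\cdot(c/\bar c)^\theta$. The Weil pairing remains equivariant, and $\Tb=J[2]$. The representation $V$ is crystalline at $2$ and is induced from an algebraic Hecke character of $M$.

Index the Hodge--Tate weights of $J$ by $(\Z/\ell)^\times$. They form the characteristic function $f_0$ of the CM type $\{1,\dots,(\ell-1)/2\}$, and the weights of $V$ are $f_0+\theta(2f_0-1)$. This CM type is non-degenerate, because $B_{1,\chi}\neq0$ for odd $\chi$. That is, the translates of $2f_0-1$ span the odd rational functions on $(\Z/\ell)^\times$.

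Since $-1$ is not a square mod $\ell$, there is an odd injective integer-valued function $f$ on $(\Z/\ell)^\times$ which is positive exactly on the squares. We can choose $\theta$ with $\theta(2f_0-1)=mf$, for infinitely many integers $m\geq2$. The weights of $V$ are then distinct. Since $2$ is a square mod $\ell$, the sum of the eigenlines indexed by squares is stable under $G_{\Q_2}$. It is defined over $\Q_2$ and provides $V^+$.

The Galois group of $4bx^\ell+1$ is $\overline G=\F_\ell\rtimes\F_\ell^\times$, and $\Tb$ is the space of vectors of even weight in its permutation module. This module is absolutely irreducible. Its first cohomology vanishes, because the normal subgroup $\F_\ell$ has odd order and no invariants. By automorphic induction \cite{AC}, $V$ comes from a cuspidal $\Pi$. Thus $(\Pi,T)$ satisfies (1)--(3).

Finally take $q=\ell$. By the choice of $b$, the extension $\Q_\ell(\sqrt[\ell]{4b})$ is totally ramified with discriminant exponent $\ell$. So $I_\ell$ maps onto $\overline G$, and $\Tb^{I_\ell}=V^{I_\ell}=0$. The Swan conductor of $V$ equals that of $\Tb$, which is $1$. The conductor exponent is therefore $\ell$, which is odd. An element of order $\ell-1$ in $\overline G$ fixes exactly a line in $\Tb$. This verifies (4b), and we conclude by Theorem \ref{main} and Proposition \ref{relative}.
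\end{proof}

\end{document}
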